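\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\nc}{\newcommand}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fn}{\mathfrak n}
\nc{\fl}{\mathfrak l}\nc{\fq}{\mathfrak q}\nc{\CO}{\mathcal O}
\nc{\Z}{\mathbb Z}\nc{\C}{\mathbb C}
\nc{\Hom}{\operatorname{Hom}}\nc{\Ext}{\operatorname{Ext}}
\nc{\ch}{\operatorname{ch}}\nc{\sgn}{\operatorname{sgn}}
\nc{\sq}{\operatorname{sq}}
\newtheorem*{thm}{Theorem}\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}\newtheorem*{cor}{Corollary}

\begin{document}
\setcounter{section}{-1}
\title[Integral root subsystems and blocks]
{Integral root subsystems determine the blocks of Kac-Moody superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the blocks of the category $\CO$ over a finite-dimensional or affine
symmetrizable Kac-Moody superalgebra. The integral roots of a non-critical
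weight generate a root subsystem, which is the set of real roots of another
superalgebra. We prove that the corresponding blocks of the two superalgebras
are equivalent. This is the super analogue of the reduction to integral blocks
due to Soergel and Fiebig; on characters it gives the formula conjectured by
Gorelik and Kac.
\end{abstract}
\maketitle

\section{Introduction}
We show that a non-critical block of the category $\CO$ over a Kac-Moody
superalgebra can be recovered from its integral root subsystem.

Let $\fg$ be a finite-dimensional or affine symmetrizable Kac-Moody
superalgebra. By~\cite{H}, this includes every indecomposable symmetrizable
Kac-Moody superalgebra with an isotropic real root. M.~Gorelik and
A.~Shaviv~\cite{GSh} introduced generalized reflection root systems (GRRSs)
with two examples in mind: the real roots of $\fg$, and the subsystem
$\Delta_\lambda$ attached in~\cite{GK2} to a non-critical weight $\lambda$.
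The classification of GRRSs shows that $\Delta_\lambda$ is the set of real
roots of a superalgebra $\fg'$, which need not be a subalgebra of $\fg$.
M.~Gorelik and V.~Kac~\cite{GK2} conjectured, and checked in many cases, that
corresponding simple highest weight modules over $\fg$ and $\fg'$ satisfy
\begin{equation}\label{eq:GK}
De^{\rho}\ch L=D'e^{\rho'}\ch L',
\end{equation}
where $D,D'$ are the Weyl denominators.

Our main result, Theorem~\ref{main}, is that \emph{the block of $L$ is
equivalent to the block of $L'$}, by an equivalence which matches Verma
modules, dual Verma modules and simple modules. It holds for every
non-critical weight and every set of simple roots, in all types, including the
exceptional and the twisted ones. Formula~(\ref{eq:GK}) follows. The
equivalence also identifies data which characters do not see: homomorphisms
between Verma modules, lattices of submodules and $\Ext$-algebras.

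For Lie algebras such an equivalence follows from theorems of
W.~Soergel~\cite{So} and P.~Fiebig~\cite{F2}; for~(\ref{eq:GK}) see
also~\cite{KT}. These proofs rest on translation functors or on Enright
functors for all simple roots, and the lack of both for superalgebras is the
obstacle named in~\cite{GK2}. For $\mathfrak{gl}(m|n)$ the equivalence is due
to S.-J.~Cheng, V.~Mazorchuk and W.~Wang~\cite{CMW}; their method needs $\fg'$
to be a Levi subalgebra. Strongly typical blocks of finite-dimensional
superalgebras were treated in~\cite{G}, and several families of blocks of
$G(3)$ in~\cite{CCL}.

We deform the highest weights and describe the modules with a Verma flag by
linear algebra on the linkage graph. This idea comes
from~\cite{AJS},~\cite{BM},~\cite{F3}; highest weight categories are also
compared in small codimension in~\cite{R}. Each edge of the graph carries a
line spanned by a Shapovalov element (see~\cite{Mu} for these elements). To
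obtain an equivalence it is enough to identify these lines for $\fg$ and $\fg'$
correctly in codimension two. The Shapovalov form fixes each identification up
to a sign, and the main task is to choose the signs coherently.

In Section~\ref{sect:def} we give the definitions and state the main theorem.

In Section~\ref{sect:deform} we reduce the theorem to a problem on the rank
two pieces (faces) of the linkage graph.

In Section~\ref{sect:refl} we study the effect of even and odd reflections.

In Section~\ref{sect:face} we solve the problem for a single face.

In Section~\ref{sect:iso} we solve it simultaneously for all faces whose roots
are isotropic.

In Section~\ref{sect:signs} we choose the signs on the whole graph and finish
the proof.

\section{Definitions and the main theorem}\label{sect:def}
In this section we introduce the linkage graph and the superalgebra $\fg'$.

\subsection{Notation}
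Let $\fg$ be an indecomposable symmetrizable Kac-Moody superalgebra over $\C$
of finite or affine type, with Cartan subalgebra $\fh$ and a linearly
independent set $\Sigma_0$ of simple roots; see~\cite{GSe},~\cite{GK3}. (Thus
$\mathfrak{gl}(n|n)$ replaces $\mathfrak{psl}(n|n)$.) Let $\Delta$ be the set
of roots and $Q:=\Z\Delta$. In the affine case the imaginary roots are the
non-zero multiples of a root $\delta$, and $\Delta$ is finite modulo $\delta$.
In the finite case all conditions involving $\delta$ should be omitted.

A real root $\alpha$ is \emph{reduced} if $\alpha/2\notin\Delta$. The word
\emph{isotropic} is applied to real roots only. For non-isotropic $\alpha$ we
set $\langle\nu,\alpha^\vee\rangle:=2(\nu,\alpha)/(\alpha,\alpha)$ and denote
the corresponding reflection by $s_\alpha$.

A \emph{base} is a set of simple roots obtained from $\Sigma_0$ by a chain of
ordinary and odd reflections $\Sigma\mapsto r_\gamma\Sigma$, where
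$\gamma\in\Sigma$. Such a reflection changes the sign only of the multiples of
$\gamma$. Let $\sigma$ be the anti-involution of $U(\fg)$ which fixes $\fh$ and
interchanges the Chevalley generators. For a reduced root $\alpha$ we choose
$e_\alpha\in\fg_\alpha$ so that $f_\alpha:=\sigma(e_\alpha)$ satisfies
$[e_\alpha,f_\alpha]=h_\alpha$, where $\nu(h_\alpha)=(\nu,\alpha)$. We set
$$E:=\{\xi\in\Hom(Q,\mathbb R)\mid \xi(\delta)=1\}.$$
All subspaces and planes below lie in $\mathbb Q\Delta$.

\subsubsection{}\label{adapted}
\begin{lem}
Let $G$ be a subspace spanned by real roots, $\delta\notin G$, and let
$\xi\in E$ vanish exactly on the roots in $G$. From any base one can reach a
base containing a basis of $G$ by a chain of reflections which changes the sign
of exactly those positive roots on which $\xi$ is negative, each of them once.
\end{lem}
\begin{proof}
There are finitely many such roots. If there is one, there is a simple one, and
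we reflect in it. At the end $\xi\geq0$ on the base, so each root in $G$ is a
combination of simple roots lying in $G$.
\end{proof}

\subsubsection{}\label{facts}
Hence $\Delta\cap G$ is the root system of a finite-dimensional Levi
subalgebra. We use the following facts from the
classification~\cite{K},~\cite{vdL}.

(C1) An irreducible $\Delta\cap G$ of rank two with an isotropic root $\beta$
is either $A(1,0)=\{\pm\alpha,\pm\beta,\pm s_\alpha\beta\}$, where
$\langle\beta,\alpha^\vee\rangle=\pm1$, or
$$B(1,1)=\{\pm\alpha,\pm\alpha',\pm2\alpha',\pm\alpha\pm\alpha'\},\qquad
(\alpha,\alpha')=0,\quad(\alpha,\alpha)=-(\alpha',\alpha').$$
In both cases the form on $G$ is non-degenerate.

(C2) The only irreducible $\Delta\cap G$ of rank at most three with two
non-proportional orthogonal isotropic roots is $A(1,1)$, the root system of
$\mathfrak{gl}(2|2)$.

(C3) An isotropic root of $\Delta\cap G$ lies in at most one plane
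$F\subset G$ with $\Delta\cap F=B(1,1)$.

(C4) If $\gamma$ is an odd non-isotropic real root, then
$(\alpha,\alpha)\in\Z(\gamma,\gamma)$ for all $\alpha\in\Delta$.

\subsection{The linkage graph}\label{graph}
All weights are shifted by $\rho$. Fix a non-critical weight $\lambda_0$, that
is, $(\lambda_0,\delta)\neq0$. Let $\Phi$ be the set of reduced non-isotropic
roots $\alpha$ for which $\langle\lambda_0,\alpha^\vee\rangle$ is an integer,
and is odd if $\alpha$ is odd. This set depends only on $\lambda_0+Q$.

For $\lambda\in\lambda_0+Q$ and a positive root $\alpha$ we draw an arrow
$$\begin{array}{ll}
\lambda\to s_\alpha\lambda&\text{if }\alpha\in\Phi\text{ and }
\langle\lambda,\alpha^\vee\rangle>0,\\
\lambda\to\lambda-\alpha&\text{if }\alpha\text{ is isotropic and }
(\lambda,\alpha)=0.\end{array}$$
We call $\alpha$ the \emph{root} of this arrow. An \emph{edge} is an arrow
without its orientation; the edges do not depend on the base. An edge is
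isotropic if its root is. Let $\Lambda$ be the connected component of
$\lambda_0$. For a subspace $G$ let $\Lambda_G$ be the graph with the vertices
of $\Lambda$ and the edges whose roots lie in $G$.

\subsubsection{The integral Weyl group}\label{weyl}
The group $W$ generated by $s_\alpha$, $\alpha\in\Phi$, acts on $\Lambda$. It
acts on $E$ as a discrete Euclidean reflection group, with the chamber
$E^+:=\{\xi\mid\xi(\Phi^+)>0\}$. By~\cite{B}, Ch.~V, \S3, the reflections in the
walls of $E^+$ form a set $S$ of Coxeter generators, the closure of $E^+$ meets
each orbit once, and the pointwise stabilizer of any subset of $E$ is generated
by reflections. The same applies to the group $W_G$ generated by $s_\alpha$,
$\alpha\in\Phi\cap G$.

Choose $c\in\C$ with $\operatorname{Re}c(\lambda_0,\delta)=1$ and
$\operatorname{Re}c(\alpha,\alpha)\neq0$ for all $\alpha\in\Phi$. Then
$\lambda\mapsto\xi_\lambda:=\operatorname{Re}c(\lambda,-)$ is a
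$W$-equivariant map $\Lambda\to E$. For $\alpha\in\Phi$ the number
$\xi_\lambda(\alpha)$ is a fixed non-zero multiple of
$\langle\lambda,\alpha^\vee\rangle$. Hence $\lambda$ and $\xi_\lambda$ have the
same stabilizer.

\subsection{The integral subsystem}\label{subsystem}
Following~\cite{GK2},~\cite{GK3}, let $\Delta_\lambda$ be the smallest set of
real roots which contains $\Phi$ and the isotropic roots orthogonal to
$\lambda$, and is closed under the following operations on its elements
$\alpha,\beta$:
\begin{itemize}
\item passing to $s_\alpha\beta$, if $(\alpha,\alpha)\neq0$;
\item passing to the root in $\{\beta\pm\alpha\}$, if
$(\alpha,\alpha)=0\neq(\alpha,\beta)$;
\item passing to $2\alpha$, if this is a root.
\end{itemize}
We use two results of~\cite{GK3}. First, $\Delta':=\Delta_\lambda$ is the same
for all $\lambda\in\Lambda$; thus it contains the roots of all edges of
$\Lambda$. Second, each irreducible component of $\Delta'$ is the set of real
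roots of a symmetrizable Kac-Moody superalgebra, necessarily of finite or affine
type, or is $A(1|1)^{(2)}$. The latter system is the bijective quotient
$A(1,1)_{1/2}$ of $A(1,1)^{(1)}$, see~\cite{GSh}, Sections 5 and 6.

Thus there are a direct sum $\bar\fg$ of Kac-Moody superalgebras of finite or
affine type and a homomorphism $\psi$ from its root lattice to $Q$ which
preserves the form and the parity and maps the real roots bijectively onto
$\Delta'$. It maps the imaginary roots to non-zero multiples of $\delta$. A
base $\Sigma$ of $\fg$ determines a base $\Sigma'$ of $\bar\fg$, with the
positive real roots $\Delta'\cap\Delta^+$. If a multiple of $\gamma\in\Sigma$
lies in $\Delta'$, then a multiple of $\gamma$ lies in $\Sigma'$, and $r_\gamma$
acts on $\Sigma'$ as the reflection in that root. Otherwise $r_\gamma$ does not
change $\Sigma'$.

\subsubsection{}\label{halves}
\begin{lem}
If $\gamma\in\Delta$, $2\gamma\in\Delta'$ and
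$\langle\lambda_0,\gamma^\vee\rangle\in\Z$, then $\gamma\in\Delta'$.
\end{lem}
\begin{proof}
Normalize the form by $(\gamma,\gamma)=2$. By (C4), $(\lambda_0,-)$ is integral
on the generators of $\Delta'$, and so on $\Delta'$. If the component of
$2\gamma$ has no isotropic roots, then by minimality it consists of elements of
$\Phi$ and their doubles, so $\gamma\in\Phi$. Otherwise $(\gamma,\beta)\neq0$
for an isotropic $\beta\in\Delta'$, by~\cite{GSh}, Lemma 2.2.2. The plane
spanned by $\beta,\gamma$ has type $B(1,1)$. Its even reduced root
$\alpha=\beta\pm\gamma$ has $(\alpha,\alpha)=-2$ and
$(\lambda_0,\alpha)\in\Z$. Hence $\alpha\in\Phi$ and $\gamma\in\Delta'$.
\end{proof}

Therefore $\Delta'$ defines the same set $\Phi$ and the same graph $\Lambda$
as $\Delta$.

\subsection{The blocks}
As in~\cite{GK2}, we give $\bar\fg$ the Cartan subalgebra of $\fg$. Let
$\fn'^{\pm}$ be the nilpotent parts of $\bar\fg$ and set
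$$\fg':=\fn'^-\oplus(\fh\oplus\C\mathbf c)\oplus\fn'^+,\qquad
[e'_\alpha,f'_\alpha]=h_\alpha-\tfrac12(\alpha,\alpha)\mathbf c\quad
(\alpha\in\Sigma_0').$$
Here $\fh$ acts through $\psi$, and $\mathbf c$ is central and acts by $1$ in
all modules. If $\Sigma'_0$ is linearly independent in $\fh^*$, the term with
$\mathbf c$ only shifts the weights by $\rho'$. In general it replaces $\rho'$,
which may not exist in $\fh^*$.

For both algebras and for every base we label the weights so that the Verma
module $M(\lambda)$ has a highest vector $v_\lambda$ of weight $\lambda$, on
which $[e_\alpha,f_\alpha]$ acts by $(\lambda,\alpha)-\frac12(\alpha,\alpha)$
for simple $\alpha$. Let $M^\vee(\lambda)$ be its $\sigma$-dual and $L(\lambda)$
its simple quotient. The parity of a vector is prescribed by its weight and
will be ignored.

The block $\CO(\Lambda)$ is the category of weight $\fg$-modules which are
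locally finite over $\fn^+$ and whose simple subquotients are among
$L(\lambda)$, $\lambda\in\Lambda$. A prime always marks the corresponding
object for $\fg'$.

\subsection{}\label{main}
\begin{thm}
For every non-critical $\lambda_0$ there is a $\C$-linear equivalence
$$\CO(\Lambda)\overset{\sim}{\longrightarrow}\CO'(\Lambda)$$
which sends $M(\lambda)$, $M^\vee(\lambda)$, $L(\lambda)$ to $M'(\lambda)$,
$M'^\vee(\lambda)$, $L'(\lambda)$ for all $\lambda\in\Lambda$.
\end{thm}

\subsubsection{}
\begin{cor}
(i) Up to equivalence, the block of a non-critical $L(\lambda)$ depends only on
the lattice $\Z\Delta_\lambda$ with its form, the subset
$\Delta_\lambda\cap\Delta^+$ and the functional $(\lambda,-)$ on this lattice.

(ii) Formula~(\ref{eq:GK}) holds for all non-critical weights.
\end{cor}
\begin{proof}
The category $\CO'(\Lambda)$ is constructed from the data in (i). The
equivalence gives $[M(\lambda):L(\mu)]=[M'(\lambda):L'(\mu)]$. So the simple
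characters have the same expansions in Verma characters, which is (ii).
\end{proof}

\subsubsection{Examples}
In the following cases $\fg'$ is not a Levi subalgebra.

Let $\fg=\mathfrak{osp}(2m_1+2m_2|2n_1+2n_2)$ with $m_i\geq2$, $n_i\geq1$.
Suppose that $\lambda$ has $m_1|n_1$ coordinates in $\Z$ and $m_2|n_2$
coordinates in $\frac12+\Z$, and is atypical in both groups. Its block is
equivalent to a block of
$\mathfrak{osp}(2m_1|2n_1)\oplus\mathfrak{osp}(2m_2|2n_2)$.

Let $\fg=A(m,n)^{(1)}$ with the standard form. Let $\lambda$ be atypical, with
$(\lambda,\alpha)\in\Z$ for the roots of $A(m,n)$ and with
$(\lambda,\delta)=p/u\neq0$ in lowest terms, $u>1$. Then $\Delta_\lambda$ is
obtained from the set of real roots by replacing $\delta$ with $u\delta$. So
this block at the shifted level $p/u$ is equivalent to a block of $\fg$ at the
shifted level $p$.

\subsection{Faces}\label{faces}
Let $F$ be a plane. A component of $\Lambda_F$ is a \emph{face} if it has edges
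with two different roots. Otherwise it is a path, possibly a point, and we call
it a \emph{string}. A face is called \emph{non-isotropic}, \emph{isotropic} or
\emph{mixed} according to its edges. A non-isotropic face is an orbit of the
dihedral group $W_F$.

\begin{lem}
(i) For an isotropic or mixed face one has $\delta\notin F$ and
$\Delta\cap F\subset\Delta'$.

(ii) An isotropic face is a grid $\lambda+\Z\beta+\Z\beta'$, where
$\Delta\cap F=\{\pm\beta,\pm\beta'\}$ and $(\beta,\beta')=0$.

(iii) In a mixed face all vertices and isotropic edges are $W_F$-conjugate to
those of one path $\lambda+\Z\beta$. The vertices of this path are pairwise
non-conjugate, unless $\Delta\cap F=B(1,1)$ and $\alpha,\alpha'\in\Phi$. In that
case $s_\alpha s_{\alpha'}$ reverses the path about the middle of an edge; we
call this edge and its $W_F$-conjugates \emph{folded}.

(iv) If $\gamma\in\Phi$ and $\langle-,\gamma^\vee\rangle$ is positive at one end
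of an isotropic edge and negative at the other, then the edge is folded. An
edge is folded in at most one face.
\end{lem}
\begin{proof}
Let the face have an isotropic edge with root $\beta$. Suppose $\delta\in F$.
Then the form vanishes on $F$, and all vertices define the same functional on
$F$. It is non-zero on $\delta$, so all edges have the same root, a
contradiction. If $\Delta\cap F$ is reducible, (i)--(iii) are clear.

Otherwise use (C1) and project the face orthogonally to $\C F$. The edges
preserve $(\lambda,\lambda)$, so the image lies on the two isotropic lines.
Each isotropic edge lies on one of these lines, and each reflection
interchanges them. Thus the face has a non-isotropic edge or passes through the
origin. In the latter case $\alpha\in\Phi$, so the face is mixed in either
case. Now $\beta$ and any reduced non-isotropic root generate $\Delta\cap F$,
which gives (i). Two points of one line can be conjugate only if $-1\in W_F$.
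Then $\alpha'\in\Phi$, so the points lie in $(\frac12+\Z)\beta$. This
gives (iii).

In (iv) one has $|\langle\beta,\gamma^\vee\rangle|\geq2$. So $\beta,\gamma$ span
a plane of type $B(1,1)$, the two values are $\pm1$, and the midpoint of the
edge is orthogonal to this plane. Hence both $\alpha^\vee$ and $\alpha'^\vee$
take the values $\pm1$ at the ends, and the edge is folded. For uniqueness
apply (C3) to the span of the roots orthogonal to the midpoint.
\end{proof}

\section{The deformed category $\CO$}\label{sect:deform}
In this section we reduce Theorem~\ref{main} to codimension two. Everything in
\S\S\ref{rings}--\ref{diagrams} applies to both $\fg$ and $\fg'$.

\subsection{Notation}\label{rings}
Let $A$ be the completion of the symmetric algebra of $\fh$ at zero, let
$\tau:\fh\to A$ be the inclusion, and set $\hat\alpha:=\tau(h_\alpha)$. Let
$k_\alpha$ be the fraction field of $A/\hat\alpha$. By $R$ we denote either $A$
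or its completed localization at a prime of height at most two. Its fraction
field is $K$ and its residue field is $k$. Let $\Lambda_R:=\Lambda_G$, where
$G$ consists of those $\alpha\in\mathbb Q\Delta$ for which $\hat\alpha$ is not
invertible in $R$. For the localizations $\dim G\leq2$, so the components of
$\Lambda_R$ are strings and faces. A plane $F$ determines the ring $R$ with
$G=F$.

Let $\CO_R$ be the category of $\fg\otimes R$-modules
$M=\bigoplus_{\nu\in\lambda_0+Q}M_\nu$ which are locally finite over $\fn^+$,
with $\fh$ acting on $M_\nu$ by $\nu+\tau$. From now on $M(\lambda)$ and
$M^\vee(\lambda)$ are taken in $\CO_R$. The Shapovalov form
$\langle-,-\rangle$, with $\langle v_\lambda,v_\lambda\rangle=1$, gives
$M(\lambda)\subset M^\vee(\lambda)\subset M(\lambda)\otimes K$. Set
$$J(\lambda):=M^\vee(\lambda)/M(\lambda).$$

A \emph{flag module} is a module with a finite Verma flag. For a finite union
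$I$ of sets $\nu-\Z_{\geq0}\Sigma$, let $\CO^I_R$ consist of the modules with
weights in $I$. The following facts are standard and use only the triangular
decomposition, see~\cite{F1}.
\begin{itemize}
\item The functor $\Hom(-,M^\vee(\lambda))$ is exact on flag modules and
commutes with base change. Its value on $M(\mu)$ is $R$ if $\mu=\lambda$, and
is zero otherwise.
\item Direct summands of flag modules are flag modules. A maximal weight space
$X_\lambda$ of a flag module $X$ generates $M(\lambda)\otimes X_\lambda$, and
the quotient is a flag module.
\item For $\kappa\in I$ the functor $M\mapsto M_\kappa$ on $\CO^I_R$ is
represented by a projective flag module. So every object of $\CO_R$ is a
quotient of a direct sum of flag modules.
\end{itemize}

\subsection{The line attached to an arrow}\label{lines}
Up to a constant, the Shapovalov determinant on $M(\lambda)_{\lambda-\nu}$ is
$$\prod_{\alpha\in\Delta^+}\prod_{r\geq1}
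\bigl(2(\lambda+\tau,\alpha)-r(\alpha,\alpha)\bigr)
^{(-1)^{(r-1)p(\alpha)}\mathcal P(\nu-r\alpha)},$$
where the roots are counted with multiplicities, $p$ is the parity and
$\mathcal P$ is the Kostant partition function; see~\cite{GK1}. For $\fg'$ this
follows from the formula for $\bar\fg$.

\begin{lem}
Let $R=A$ and let $\fq$ be a prime of height one. Then $J(\lambda)_\fq=0$,
unless $\fq=(\hat\alpha)$ for an arrow $\lambda\to\mu$ with root $\alpha$. In
that case $J(\lambda)_\fq$ is the simple module $L_{k_\alpha}(\mu)$ over
$k_\alpha$.
\end{lem}
\begin{proof}
The determinant gives the lengths of the weight spaces of $J(\lambda)_\fq$.
They vanish if there is no such arrow. If $\alpha$ is non-isotropic, their
generating function is $\ch M(\mu)$; moreover, $M(\mu)\otimes k_\alpha$ is
simple, since no arrow with root $\alpha$ leaves $\mu$. If $\alpha$ is
isotropic, it is $X(\mu):=\ch M(\mu)/(1+e^{-\alpha})$; the same fact for
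$J(\mu)$ gives $\ch L_{k_\alpha}(\mu)\geq\ch M(\mu)-X(\mu-\alpha)=X(\mu)$. In
both cases the subquotient $L_{k_\alpha}(\mu)$ exhausts $J(\lambda)_\fq$.
\end{proof}

Thus multiplication by $\hat\alpha$ identifies $J(\lambda)_\fq$ with the
radical of $M(\lambda)\otimes k_\alpha$. Hence for the arrow
$a:\lambda\to\mu$ the space
$$H_a:=\Hom(M(\mu)\otimes k_\alpha,M(\lambda)\otimes k_\alpha)$$
is a line over $k_\alpha$. We view $\theta\in H_a$ as an element of
$U(\fn^-)\otimes k_\alpha$. The line $H_a$ carries the non-zero quadratic form
$$N(\theta):=\hat\alpha^{-1}\langle w,w\rangle \bmod\hat\alpha,$$
where $w\in M(\lambda)_\fq$ is any lift of $\theta v_\lambda$. The transpose
$\theta^\vee:M^\vee(\lambda)\to M^\vee(\mu)\otimes k_\alpha$ factors through
$J(\lambda)_\fq$, and for $u\in U(\fn^-)$
\begin{equation}\label{eq:transpose}
\theta^\vee(\hat\alpha^{-1}uw)=N(\theta)\,uv_\mu\in L_{k_\alpha}(\mu).
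\end{equation}
Consequently, for $\theta\neq0$ and $y\in M^\vee(\lambda)$,
\begin{equation}\label{eq:residue}
\hat\alpha\langle y,y\rangle\equiv
\langle\theta^\vee y,\theta^\vee y\rangle/N(\theta)\pmod{\hat\alpha}.
\end{equation}
A free $A$-module is the intersection of its localizations at the primes of
height one. So the maps $\theta^\vee$ give an exact sequence
\begin{equation}\label{eq:exact}
0\to M(\lambda)\to M^\vee(\lambda)\to Y(\lambda):=
\bigoplus_{a:\lambda\to\mu}M^\vee(\mu)\otimes_AH_a^*.
\end{equation}
By flatness it is exact over every $R$. Thus $J(\lambda)\subset Y(\lambda)$.

\subsection{Diagrams}\label{diagrams}
A \emph{diagram} over $R$ consists of free $R$-modules $V^\lambda$ of finite
rank, almost all zero, and of $R$-linear maps
$V^\lambda\to V^\mu\otimes_AH_a^*$ for the arrows $a:\lambda\to\mu$.
By~(\ref{eq:exact}), a flag module $X$ defines a diagram
$$V(X)^\lambda:=\Hom(X,M^\vee(\lambda)).$$
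We call the diagrams isomorphic to some $V(X)$ \emph{realizable}.

\begin{prop}
(i) The contravariant functor $V$ is fully faithful. A map $X_1\to X_2$ is
surjective if and only if all maps $V(X_2)^\lambda\to V(X_1)^\lambda$ are split
injective.

(ii) A diagram over $A$ is realizable if and only if it is realizable over the
completed localizations at all primes of height at most two.
\end{prop}
\begin{proof}
(i) Let $\tilde X$ be the module of families of $R$-linear maps
$V(X)^\lambda\to M^\vee(\lambda)$ which commute with the maps attached to the
arrows. The functor $X\mapsto\tilde X$ is left exact. By~(\ref{eq:exact}), the
evaluation map $X\to\tilde X$ is bijective for Verma modules, and hence for all
flag modules. Therefore
$\Hom(X_1,X_2)=\Hom(X_1,\tilde X_2)=\Hom(V(X_2),V(X_1))$.

A non-zero cokernel of $X_1\to X_2$ has a simple quotient, which embeds in some
$M^\vee(\lambda)\otimes k$. So surjectivity is equivalent to the injectivity of
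all maps $V(X_2)^\lambda\otimes k\to V(X_1)^\lambda\otimes k$.

(ii) Let $\lambda$ be maximal with $V^\lambda\neq0$, and let $\bar V$ be the
diagram obtained by replacing $V^\lambda$ with zero. If $\bar V=V(\bar X)$, the
arrows leaving $\lambda$ define a map $\bar X\otimes V^\lambda\to Y(\lambda)$.
Over any $R$, the diagram $V$ is realizable if and only if $\bar V$ is
realizable and this map takes values in $J(\lambda)$. Indeed, if $V=V(X)$, take
$\bar X=X/U(\fg)X_\lambda$. Conversely, take for $X$ the fibre product of
$\bar X$ and $M^\vee(\lambda)\otimes(V^\lambda)^*$ over
$J(\lambda)\otimes(V^\lambda)^*$.

By induction it remains to show that a vector $y\in Y(\lambda)_\nu$ lies in
$J:=J(\lambda)_\nu$ if this holds at all primes of height at most two. The
module $Z:=(J+Ay)/J$ has support of codimension at least three, so
$\Ext^i_A(Z,A)=0$ for $i\leq2$. Since $J$ has a free resolution of length one,
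$\Ext^1_A(Z,J)=0$. Thus $Z$ embeds in $Y(\lambda)_\nu$, whose associated primes
have height one. Hence $Z=0$.
\end{proof}

A diagram is the direct sum of its restrictions to the components of the graph.
By (i) the flag modules, and therefore all objects of $\CO_R$, decompose
accordingly. For a component $C$ of $\Lambda_R$ let $\CO_R(C)$ be the
corresponding direct factor. The block $\CO(\Lambda)$ consists of the objects
of $\CO_A(\Lambda)$ killed by the maximal ideal of $A$.

\subsection{Matchings}\label{matchings}
A \emph{matching} on a set of edges is a family of $k_\alpha$-linear isometries
$\varphi_a:(H_a,N)\to(H'_a,N')$. Each $\varphi_a$ is unique up to a sign. A
\emph{gauge transformation} multiplies $\varphi_a$ by $\eta(\lambda)\eta(\mu)$,
where $\lambda,\mu$ are the ends of $a$ and $\eta$ is a $\pm1$-valued function
on the vertices.

A matching is \emph{admissible} on a component $C$ of $\Lambda_R$ if there are
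an $R$-linear equivalence $\Theta:\CO_R(C)\to\CO'_R(C)$ and isomorphisms
$\Theta M(\lambda)\cong M'(\lambda)$ under which $\Theta$ acts on each
$H_a\otimes_AR$ by $\varphi_a$. Gauge transformations preserve admissibility.

A matching identifies the diagrams for $\fg$ with the diagrams for $\fg'$.

\begin{lem}
For a matching on $C$ the following are equivalent:

(a) it is admissible;

(b) it identifies the realizable diagrams on $C$ for $\fg$ and for $\fg'$;

(c) for each $I$ the categories $\CO^I_R(C)$ and $\CO'^I_R(C)$ have generating
families of projective flag modules whose diagrams it identifies.

Moreover, in this case $\Theta M^\vee(\lambda)\cong M'^\vee(\lambda)$.
\end{lem}
\begin{proof}
Assume (a). The module $M^\vee(\lambda)$ is the largest submodule $X$ of
$M(\lambda)\otimes K$ with $\Hom(M(\lambda),X)=R$, so $\Theta$ preserves it.
Since $\varphi_a$ is an isometry, (\ref{eq:transpose}) shows that
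$\Theta\theta=\varphi_a\theta$ is equivalent to
$\Theta(\theta^\vee)=(\varphi_a\theta)^\vee$. Thus $V(\Theta X)=V(X)$, which
gives (b).

A flag module is projective in $\CO^I_R$ if and only if every surjection onto
it from a flag module in $\CO^I_R$ splits. So (b) implies (c) by
Proposition~\ref{diagrams}~(i).

Assume (c). By Proposition~\ref{diagrams}~(i) the two generating families form
isomorphic categories, and we obtain an equivalence
$\Theta^I:\CO^I_R(C)\to\CO'^I_R(C)$. The module $M^\vee(\lambda)$ corresponds to
the functor $P\mapsto V(P)^\lambda$ on the generators. Hence $\Theta^I$ matches
the modules $M^\vee(\lambda)$ and the maps $\theta^\vee$, and,
by~(\ref{eq:exact}), the Verma modules. This gives (b).

Finally, assume (b) and construct $\Theta^I$ from all projective flag modules.
These functors preserve colimits and extend the equivalence of flag modules
given by (b), so they agree as $I$ grows. Every module is the union of its
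largest submodules lying in the categories $\CO^I_R$. Therefore the $\Theta^I$
define $\Theta$, and (a) holds.
\end{proof}

Combining this with Proposition~\ref{diagrams}~(ii), we obtain the following.

\subsubsection{}\label{localglobal}
\begin{cor}
Suppose that a matching on $\Lambda$ is admissible on all components of
$\Lambda_R$, for all completed localizations $R$ at primes of height at most
two. Then it is admissible on $\Lambda$ over $A$, and Theorem~\ref{main} holds.
\end{cor}

\section{Reflections}\label{sect:refl}
In this section we transport matchings from a base $\Sigma$ to the base
$r_\gamma\Sigma$.

\subsection{Case when $\gamma$ is non-isotropic}\label{enright}
We use the Enright functor in the form of~\cite{GSe}, which is based on the
twisted localization of~\cite{Ma}.

Let $e,h,f$ be an $\mathfrak{sl}_2$-triple with $f=\sigma(e)$ proportional to
$f_\gamma$ if $\gamma$ is even, and to $f_\gamma^2$ if $\gamma$ is odd. Let
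$m(\lambda)\in A$ be the eigenvalue of $h$ on $v_\lambda$. It equals $x-1$ for
even $\gamma$ and $(x-1)/2$ for odd $\gamma$, where
$x=\langle\lambda+\tau,\gamma^\vee\rangle$. Assume that
\begin{equation}\label{eq:generic}
\gamma\notin\Phi\quad\text{or}\quad\hat\gamma\text{ is invertible in }R.
\end{equation}
Then all elements of $m(\lambda)+\Z$ are invertible. So each $M\in\CO_R$ equals
$\C[f]\otimes M^e$, where $M^e$ is the kernel of $e$.

For $u\in\fg$ the element $u_j:=f^{-j}uf^j$ is polynomial in $j$. For $t\in R$
let $f^tM_f$ be the module of symbols $f^ty$, $y\in M[f^{-1}]$, with
$u\cdot f^ty=f^t(u_ty)$. Let $TM$ be the submodule of $f^{m(\lambda_0)}M_f$ on
which $e$ is locally nilpotent. It is the sum of the spaces $\C[f]f^{m'+1}w$,
where $w\in M^e$ and $hw=m'w$. The same construction applied to $TM$ returns
$M$.

Set $f^{(\lambda)}:=f^{m(\lambda)+1}$ for even $\gamma$ and
$f^{(\lambda)}:=f^{m(\lambda)}f_\gamma$ for odd $\gamma$. The vector
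$f^{(\lambda)}v_\lambda$ is singular of weight $s_\gamma(\lambda+\tau)$. The
resulting map from the Verma module to $TM(\lambda)$ is bijective after
inverting $f$, and hence is bijective. So $T$ is an equivalence from $\CO_R$ to
the same category with $s_\gamma\tau$ in place of $\tau$. For an arrow
$a:\lambda\to\mu$ with root $\alpha\neq\gamma$ it acts on $H_a$ by the formula
of~\cite{MFF}:
\begin{equation}\label{eq:MFF}
T\theta=f^{(\mu)}\,\theta\,(f^{(\lambda)})^{-1}.
\end{equation}
The automorphism
$\exp(\operatorname{ad}e)\exp(-\operatorname{ad}f)\exp(\operatorname{ad}e)$
commutes with $\sigma$. Twisting by it turns $T$ into an equivalence between
the categories $\CO_R$ for $\Sigma$ and for $r_\gamma\Sigma$, which sends
$M(\lambda)$ to $M(\lambda)$.

\subsubsection{}\label{norm}
Let $\Gamma$ be the function on $m(\lambda_0)+\Z$ with $\Gamma(t+1)=t\Gamma(t)$
and $\Gamma(m(\lambda_0))=1$. For $m=m(\lambda)$ set
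$$u_\gamma(\lambda):=\Gamma(m+1)\Gamma(m+2)\ \ (\gamma\text{ even}),\qquad
u_\gamma(\lambda):=\Gamma(m+1)^2\ \ (\gamma\text{ odd}).$$

\begin{lem}
For an arrow $a:\lambda\to\mu$ with root $\alpha\neq\gamma$ and $\theta\in H_a$
one has
\begin{equation}\label{eq:norm}
N(T\theta)=N(\theta)\,u_\gamma(\mu)/u_\gamma(\lambda).
\end{equation}
\end{lem}
\begin{proof}
We work at the prime $(\hat\alpha)$. For $y,y'\in M(\lambda)[f^{-1}]$ and large
$j\in\Z$ set
$B_j(y,y'):=\langle f^jy,f^jy'\rangle/\langle f^jv_\lambda,f^jv_\lambda\rangle$.
If $w,w'\in M(\lambda)^e$ have $h$-weight $m+d$, then
$$B_j(f^iw,f^iw')=\frac{\Gamma(j+i+1)}{\Gamma(j+1)}\,
\frac{\Gamma(m+d+1)}{\Gamma(m+1)}\,
\frac{\Gamma(m+1-j)}{\Gamma(m+1-j+d-i)}\,\langle w,w'\rangle,$$
where each quotient stands for a finite product. Vectors with different $(i,d)$
are orthogonal. Thus $B_j$ is rational in $j$. It is regular at $j=m+1$ if one
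of its arguments is a sum of vectors $f^iw$ with $i\geq d$, that is, if it lies
in $f^{-m-1}TM(\lambda)$.

The identity $B_j(u_jy,y')=B_j(y,(\sigma u)_jy')$ now shows that $B_{m+1}$
defines a contravariant form on $TM(\lambda)$. For $w\in M(\lambda)^e$ of
$h$-weight $m'$, the norm of $f^{m'+1}w$ for this form is
$\Gamma(m'+1)\Gamma(m'+2)\langle w,w\rangle$, up to a common factor.

If $\gamma$ is even, apply this to $v_\lambda$ and to a lift of
$\theta v_\lambda$ in $M(\lambda)^e$. If $\gamma$ is odd, apply it to
$f_\gamma v_\lambda$ and to a lift of $f_\gamma\theta v_\lambda$. Here
$f_\gamma$ lowers the $h$-weight by one, and
$\langle f_\gamma v_\nu,f_\gamma v_\nu\rangle$ is a constant multiple of
$m(\nu)$. In both cases we get~(\ref{eq:norm}).
\end{proof}

\subsubsection{}\label{primitive}
Let $R$ correspond to a plane containing $\alpha$, so that $R/\hat\alpha$ is a
discrete valuation ring. Call $\theta\in H_a\otimes_AR$ \emph{primitive} if it
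generates $\Hom(M(\mu)/\hat\alpha,M(\lambda)/\hat\alpha)$. Equivalently, its
coefficients lie in $R/\hat\alpha$ and its reduction
$\bar\theta\in U(\fn^-)\otimes k$ is non-zero.

Conjugation by $f^t$ is an automorphism of $U(\fn^-)[f^{-1}]$ which is
polynomial in $t$. So~(\ref{eq:MFF}) preserves primitivity, as well as the
injectivity of the homomorphism $\bar\theta$. This holds even
if~(\ref{eq:generic}) fails for $R$.

\subsection{Case when $\gamma$ is isotropic}\label{odd}
Now $\CO_R$ does not change. The Verma module $\tilde M(\lambda)$ for
$r_\gamma\Sigma$ is the submodule of $M(\lambda)$ generated by
$f_\gamma v_\lambda$. This vector has the norm
$$u_\gamma(\lambda):=(\lambda+\tau,\gamma).$$
Checking at the primes of height one by Lemma~\ref{lines}, we get
\begin{equation}\label{eq:oddVerma}
\tilde M(\lambda)=M(\lambda)\cap u_\gamma(\lambda)M^\vee(\lambda).
\end{equation}
So for an edge with root $\alpha\neq\gamma$ the line $H_a$ does not change, and
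its quadratic form changes as in~(\ref{eq:norm}).

An arrow $\lambda\to\mu$ with root $\gamma$ is reversed. Its line is spanned by
$f_\gamma$ before the reflection and by $e_\gamma$ after it. These two elements
induce maps
\begin{equation}\label{eq:oddedge}
M(\mu)/\tilde M(\mu)\to\tilde M(\lambda)/\hat\gamma M(\lambda)\to
\hat\gamma M(\mu)/\hat\gamma\tilde M(\mu)
\end{equation}
whose composition is the multiplication by $\hat\gamma$.

\subsection{}\label{transport}
\begin{lem}
Let $\gamma\in\Sigma$. For each edge, except for the edges with root $\gamma$
when $\gamma\in\Phi$, the reflection induces a bijection between the isometries
$H_a\to H'_a$ for $\Sigma$ and for $r_\gamma\Sigma$. If~(\ref{eq:generic})
holds, these bijections identify the admissible matchings on each component of
$\Lambda_R$.
\end{lem}
\begin{proof}
Let $u'_\gamma$ be the factor for the corresponding reflection of $\fg'$, with
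$u'_\gamma=1$ if $\Sigma'$ does not change. If $\gamma\in\Delta'$, then
$u_\gamma=u'_\gamma$ and we set $v_\gamma:=1$. Otherwise $u_\gamma(\lambda)$
and $u'_\gamma(\lambda)$ are units of $A$ for $\lambda\in\Lambda$, by
\S\ref{subsystem} and Lemma~\ref{halves}. We then choose
$v_\gamma(\lambda)\in A$ with $v_\gamma^2=u_\gamma/u'_\gamma$.

Transport $\varphi_a$ by the two reflections and multiply it by
$v_\gamma(\mu)/v_\gamma(\lambda)$. By~(\ref{eq:norm}) the result is an isometry.
An equivalence $\Theta$ is transported in the same way, and the factors
$v_\gamma$ rescale the isomorphisms $\Theta M(\lambda)\cong M'(\lambda)$.

For isotropic $\gamma\in\Delta'$ we keep $\Theta$; it preserves the modules
$\tilde M(\lambda)$ by~(\ref{eq:oddVerma}). On an edge with root $\gamma$ we
replace $f_\gamma\mapsto\pm f'_\gamma$ by $e_\gamma\mapsto\pm e'_\gamma$ with
the same sign. By~(\ref{eq:oddedge}) this is the action of $\Theta$.
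\end{proof}

\subsection{Common Levi subalgebras}\label{levi}
Let $G$ be spanned by real roots, with $\delta\notin G$ and
$\Delta\cap G\subset\Delta'$. Suppose that $\Sigma$ contains a basis of $G$.
Then $\Sigma\cap G=\Sigma'\cap G$, and this set defines a common Levi
subalgebra $\fl$ of $\fg$ and $\fg'$. The lines $H_a,H'_a$ for the edges of
$\Lambda_G$ are computed in $\fl$, so we have the identity matching
$\varphi^G$ on $\Lambda_G$.

It is admissible on each component $C$ of $\Lambda_R$ contained in $\Lambda_G$.
Indeed, the sum $M^{top}$ of the weight spaces with weights in $C+G$ is an
exact functor of $M\in\CO_R(C)$. It generates $M$ and is killed by $\fg_\alpha$
for $\alpha\in\Delta^+\setminus G$. Hence this functor is inverse to parabolic
induction, and both $\CO_R(C)$ and $\CO'_R(C)$ are equivalent to the same
category for $\fl$.

\begin{prop}
For any base the following hold.

(i) Every edge has exactly two isometries $H_a\to H'_a$.

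(ii) If $G$ is spanned by real roots, $\delta\notin G$ and
$\Delta\cap G\subset\Delta'$, then there is a matching $\varphi^G$ on
$\Lambda_G$ which is admissible on all faces contained in $\Lambda_G$.

(iii) Every matching is admissible on every string in $\Lambda_R$.
\end{prop}
\begin{proof}
Assertions (i) and (ii) follow from the above by Lemmas~\ref{adapted}
and~\ref{transport}; for (i) take $G=\mathbb Q\alpha$.

All matchings on a string are gauge equivalent, so it suffices to find one
admissible matching. For a point take $G=0$. Let the string have the root
$\alpha$. A root $\gamma\in\Phi^+\setminus\{\alpha\}$ violating
(\ref{eq:generic}) is orthogonal to the vertices of the string, and so to
$\alpha$. There is at most one such $\gamma$. Indeed, two of them would span a
plane with $\alpha$ in its radical. This plane is orthogonal to the vertices,
so it does not contain $\delta$; but a finite rank two system with two
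independent non-isotropic roots is non-degenerate. Since
$\gamma\notin\mathbb Q\alpha+\mathbb Q\delta$, we can apply
Lemma~\ref{adapted} to $G=\mathbb Q\alpha$ with $\xi(\gamma)>0$. Then all
reflections in the chain satisfy~(\ref{eq:generic}).
\end{proof}

\subsection{Integral simple roots}\label{squares}
Let $\alpha\in\Sigma\cap\Phi$ and $s:=s_\alpha$. Then $s$ acts on $A$,
trivially modulo $\hat\alpha$. For an edge $a$ with root $\beta\neq\alpha$ and
$\theta\in H_a$, let $\theta^s\in H_{sa}$ be obtained by applying $s$ to the
coefficients in~(\ref{eq:MFF}), taken for $\gamma=\alpha$. If
$\varphi_a\theta=c\theta'$, we set $(s_*\varphi_a)\theta^s:=s(c)\theta'^s$. By
\S\ref{enright} and~(\ref{eq:norm}) this is an isometry. Moreover, if $C$ is a
face whose plane does not contain $\alpha$, then $s_*$ sends the admissible
matchings on $C$ to admissible matchings on $sC$.

On the edge joining $\lambda$ and $s\lambda$ a matching has the form
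$f_\alpha^n\mapsto b(\lambda)f'^n_\alpha$ with $b(\lambda)=\pm1$. We set
$b(\lambda):=1$ if $s\lambda=\lambda$.

\begin{lem}
Let $F$ be spanned by $\alpha,\beta$. If $\varphi$ is admissible on the
component of $\Lambda_F$ containing $a:\lambda\to\mu$, then
$\varphi_{sa}=b(\lambda)b(\mu)\,s_*\varphi_a$.
\end{lem}
\begin{proof}
Let $R$ correspond to $F$; then $s$ acts trivially on $k$. Take primitive
$\theta,\theta'$, so that $\theta^s,\theta'^s$ are primitive as well. Write
$\varphi_a\theta=c\theta'$ and $\varphi_{sa}\theta^s=c_1\theta'^s$. Then
$c_1=\pm s(c)$, and $c,c_1$ are units by admissibility.
Reducing~(\ref{eq:MFF}) we get
$$\bar\theta^s f_\alpha^{\langle\lambda,\alpha^\vee\rangle}=
\mathrm{const}\cdot f_\alpha^{\langle\mu,\alpha^\vee\rangle}\bar\theta,$$
with the same non-zero constant for $\fg'$. After moving the negative powers to
the other side, this is an equality of two non-zero compositions of
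homomorphisms between Verma modules over $k$. Applying $\Theta$ we obtain
$\bar c_1=b(\lambda)b(\mu)\bar c$, which determines the sign.
\end{proof}

\section{The case of a single face}\label{sect:face}
In this section $C$ is a face with the plane $F$, and $R$ is the corresponding
ring. We prove the following theorem.

\subsection{}\label{oneface}
\begin{thm}
Admissible matchings on $C$ exist, and any two of them are gauge equivalent.
\end{thm}

For isotropic and mixed faces the existence follows from
Lemma~\ref{faces}~(i) and Proposition~\ref{levi}~(ii).

\subsection{Existence for a non-isotropic face}
Here $\fg$ and $\fg'$ may have different roots in $F$, and $W_F$ may be
infinite. We compute the projective modules. The answer refines the
multiplicity one theorem in rank two, see~\cite{J}.

Define $\ell:C\to\Z$, up to a constant, by the finite sum
$$\ell(\lambda)-\ell(\mu)=\frac12\sum_{\gamma\in\Phi^+\cap F}
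\bigl(\sgn\langle\lambda,\gamma^\vee\rangle-
\sgn\langle\mu,\gamma^\vee\rangle\bigr).$$
Up to reversing all arrows, $C$ is the Bruhat graph of the dihedral group $W_F$
or of its cosets by a simple reflection, and $\ell$ is its rank function. Write
$\lambda\succeq\mu$ if there is a directed path from $\lambda$ to $\mu$. We use
two properties of these graphs. Every finite subset has a lower bound. For
$\lambda\succeq\kappa$, the number of arrows $\lambda\to\mu$ with
$\mu\succeq\kappa$ is $\ell(\lambda)-\ell(\kappa)$.

Lemmas~\ref{order} and~\ref{projective} hold for both $\fg$ and $\fg'$.

\subsubsection{}\label{order}
\begin{lem}
Let $a:\lambda\to\mu$ be an arrow of $C$ with root $\alpha$, and let $\theta$
be primitive. Then $\bar\theta$ is injective, and $N(\theta)$ has order
$\ell(\lambda)-\ell(\mu)-1$ in $R/\hat\alpha$.
\end{lem}
\begin{proof}
If $\alpha$ is simple, take $\theta=f_\alpha^n$. It is injective, $N(\theta)$ is
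a constant and $\ell(\lambda)-\ell(\mu)=1$. By Lemma~\ref{adapted} it suffices
to show that both assertions are invariant under $r_\gamma$ for
$\gamma\neq\alpha$.

If $\gamma$ is isotropic, then $u_\gamma$ is invertible in $R$ at all vertices
of $C$, so the Verma modules do not change. If $\gamma$ is non-isotropic, use
\S\ref{primitive} and~(\ref{eq:norm}). For $\gamma\notin\Phi\cap F$ the factor
$u_\gamma$ is a unit and $\ell$ does not change. For $\gamma\in\Phi\cap F$ the
order of $u_\gamma(\nu)$ is $\sgn\langle\nu,\gamma^\vee\rangle$ plus a constant,
while $\ell(\nu)$ is replaced by $\ell(\nu)-\sgn\langle\nu,\gamma^\vee\rangle$.
So both sides change by the same amount.
\end{proof}

\subsubsection{}\label{projective}
Fix $I$ and $\kappa\in I\cap C$. Since $R$ is complete, $L_k(\kappa)$ has a
projective cover $P$ in $\CO^I_R(C)$. These covers are flag modules and form a
generating family. Take $\pi\in P_\kappa$ which maps to $v_\kappa$ under a
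surjection $P\to M(\kappa)$. Define a $K$-valued form on
$V^\lambda:=V(P)^\lambda$ by
$\langle x,y\rangle:=\langle x(\pi),y(\pi)\rangle$. Let $d_\lambda$ be the
product of $\hat\alpha$ over the arrows $\lambda\to\mu$ with $\mu\succeq\kappa$.

\begin{lem}
Let $\lambda\in I\cap C$. If $\lambda\succeq\kappa$, then
$V^\lambda=Rx_\lambda$, where $d_\lambda\langle x_\lambda,x_\lambda\rangle$ is a
unit. Otherwise $V^\lambda=0$. For a primitive $\theta$ the map
$\theta^\vee:V^\lambda\to V^\mu/\hat\alpha$ is surjective.
\end{lem}
\begin{proof}
The surjectivity follows from the injectivity of $\bar\theta$ and the
projectivity of $P$. The case $\lambda=\kappa$ is clear, and $V^\lambda=0$
unless $\lambda-\kappa\in\Z_{\geq0}\Sigma$. We use induction on the height of
$\lambda-\kappa$.

Let $\lambda\neq\kappa$. By~(\ref{eq:exact}),
$$J^\lambda:=V^\lambda/\Hom(P,M(\lambda))\ \subset\
\bigoplus_{\lambda\to\mu}V^\mu/\hat\alpha.$$
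Since $\Hom(P,L_k(\lambda))=0$, we have
$V^\lambda\otimes k=J^\lambda\otimes k$. So $V^\lambda=0$ unless
$\lambda\succ\kappa$. In the latter case $J^\lambda$ lies in the sum of
$R/\hat\alpha$ over the factors of $d_\lambda$, and it maps onto each summand.
As $k$ is infinite, some $x\in V^\lambda$ maps to a generator of each summand.

One has $d_\lambda x\in\Hom(P,M(\lambda))$, so
$r:=d_\lambda\langle x,x\rangle$ lies in $R$. By~(\ref{eq:residue}) and
Lemma~\ref{order}, the order of $r$ in $R/\hat\alpha$ is
$$(\ell(\lambda)-\ell(\kappa)-1)-(\ell(\mu)-\ell(\kappa))
-(\ell(\lambda)-\ell(\mu)-1)=0.$$
Thus $r$ is a unit. Hence $y\mapsto d_\lambda\langle x,y\rangle$ induces a
surjection $J^\lambda\to R/d_\lambda$. Both modules have length one at each
prime factor of $d_\lambda$, and $J^\lambda$ has no other associated primes. So
this map is bijective, and $x$ generates $V^\lambda$ by Nakayama's lemma.
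\end{proof}

\subsubsection{}
Let $C(\kappa,I):=\{\lambda\in I\cap C\mid\lambda\succeq\kappa\}$. On its edges
define primitive elements $\theta_a$ by $\theta_a^\vee x_\lambda=x_\mu$, and
define $\theta'_a$ in the same way. The ratios
$q_\lambda:=\langle x_\lambda,x_\lambda\rangle/
\langle x'_\lambda,x'_\lambda\rangle$ are units, and we can take $q_\kappa=1$.
By~(\ref{eq:residue}),
$$N(\theta_a)/N'(\theta'_a)\equiv q_\mu/q_\lambda\pmod{\hat\alpha}.$$
The left side is a square by Proposition~\ref{levi}~(i). By induction
$q_\lambda$ is a square in $k$, and hence in $R$. Rescale $x_\lambda$ so that
$q_\lambda=1$. Then $\theta_a\mapsto\theta'_a$ is a matching
$\varphi^{\kappa,I}$ on $C(\kappa,I)$ which identifies $V(P)$ with $V(P')$.

Two directed paths from $\lambda$ to $\nu$, with primitive elements chosen on
their edges, give two surjections
$M^\vee(\lambda)\otimes k\to M^\vee(\nu)\otimes k$. They are proportional, since
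$L_k(\nu)$ occurs once in $M^\vee(\lambda)\otimes k$ by Lemma~\ref{projective}.
Every isometry preserves primitivity by Lemma~\ref{order}. Call a matching
\emph{commutative} if it preserves all the above ratios.

The matching $\varphi^{\kappa,I}$ is commutative: for the elements $\theta_a$
both compositions send $x_\lambda$ to $x_\nu$, and the same holds for $\fg'$.
Every finite subset of $C$ lies in some $C(\kappa,I)$, and each edge has only
two isometries. By compactness there is a commutative matching $\varphi$ on $C$.

The signs $\varphi/\varphi^{\kappa,I}$ have the same product along all directed
paths from a given vertex to $\kappa$. So $\varphi$ is gauge equivalent to
$\varphi^{\kappa,I}$ on $C(\kappa,I)$, and it identifies $V(P)$ with $V(P')$ for
all $\kappa,I$. By Lemma~\ref{matchings}, $\varphi$ is admissible.

\subsection{Uniqueness}\label{cycles}
A \emph{cycle} is a finite set of edges with even valency at each vertex.
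Cycles are added modulo two. For a reflection $t\in W$ and an edge
$a=[\lambda,\mu]$ we have the cycle
$$\Box_ta:=a+ta+[\lambda,t\lambda]+[\mu,t\mu],\qquad\text{where }[\nu,\nu]:=0.$$
A $\pm1$-valued function on edges is evaluated on a cycle by taking the
product. It is a gauge transformation if and only if it is trivial on all
cycles.

\begin{lem}
Let $C$ be non-isotropic or mixed. Let $\eta$ be a $\pm1$-valued function on
its edges which is trivial on $\Box_ta$ for all edges $a$ and all Coxeter
generators $t$ of $W_F$. Up to a gauge transformation, $\eta$ equals $1$ on the
edges which are not folded in $C$, and is constant on the folded ones.
\end{lem}
\begin{proof}
In a $W_F$-orbit the edges $[\nu,t\nu]$, where $t$ is a Coxeter generator, form
a path or a $2n$-gon. The $2n$-gon is a sum of $n-1$ of the given cycles: start
with $[\nu,t\nu]$ and apply the generators $t',t,t',\dots$ in turn. So we may
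assume that $\eta=1$ on all these edges. Then $\eta$ is $W_F$-invariant, and
hence equals $1$ on all non-isotropic edges. By Lemma~\ref{faces}~(iii), the
non-folded isotropic edges form a path modulo $W_F$. A $W_F$-invariant gauge
transformation makes $\eta=1$ on them.
\end{proof}

Now let $\eta$ be the ratio of two admissible matchings on $C$. It does not
change under the reflections which satisfy~(\ref{eq:generic}). It is induced by
an autoequivalence of $\CO_R(C)$, so it respects all relations between
compositions of the maps $\bar\theta$.

If $C$ is isotropic, pass to a base containing $\beta,\beta'$. The relation
$f_\beta f_{\beta'}=-f_{\beta'}f_\beta\neq0$ shows that $\eta$ is trivial on the
unit squares of the grid, as required.

Otherwise let $t=s_\gamma$ be a Coxeter generator of $W_F$. Apply
Lemma~\ref{adapted} with $\xi$ on the corresponding wall of the chamber of
$W_F$. This makes $\gamma$ simple without reflecting in $\Phi\cap F$. By
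Lemma~\ref{squares}, $\eta$ is trivial on each $\Box_ta$. So the above lemma
applies, and it remains to consider a folded edge.

In this case we may assume, after an odd reflection if necessary, that
$\Sigma\cap F=\{\alpha,\beta\}$, where $\alpha$ is even and
$\alpha+\beta=\alpha'$. The face contains a triangle with the vertices
$\lambda$, $\lambda-\alpha$, $\lambda-\alpha'$ and with one folded edge. In
$M(\lambda)\otimes k$ the weight $\lambda-\alpha'$ has multiplicity two, and
$$e_\alpha f_\alpha f_\beta v_\lambda=-(\alpha,\beta)f_\beta v_\lambda\neq0.$$
So the singular vectors of this weight form a line. Hence the reduction of a
primitive element for $\lambda\to\lambda-\alpha'$ is proportional to
$f_\beta f_\alpha\neq0$. Thus $\eta$ is trivial on the triangle. This completes
the proof of Theorem~\ref{oneface}.\qed

\section{The case of isotropic edges}\label{sect:iso}
In this section we treat all isotropic faces at once.

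\subsection{}\label{isomatching}
\begin{prop}
There is a matching $\varphi^0$ on the set of isotropic edges of $\Lambda$
which is admissible on every isotropic face.
\end{prop}

\subsection{Proof of Proposition~\ref{isomatching}}
For $D(2,1,a)$, $F(4)$, $G(3)$ and their affinizations, orthogonal isotropic
roots are proportional modulo $\delta$, so there are no isotropic faces. In the
other types with isotropic roots we can normalize the form so that each real
root is, modulo $\delta$, one of $\pm\varepsilon_i\pm\varepsilon_j$,
$\pm\varepsilon_i$, $\pm2\varepsilon_i$. Here the $\varepsilon_i$ are orthogonal
and $(\varepsilon_i,\varepsilon_i)=\pm1$.

Set $n_\gamma:=2$ if $(\gamma,\gamma)=\pm1$, and $n_\gamma:=1$ otherwise. The
real roots with $n_\gamma(\lambda_0,\gamma)\in\Z$ form a set which contains the
generators of $\Delta'$ and is closed under the operations of
\S\ref{subsystem}. Hence
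\begin{equation}\label{eq:integral}
n_\gamma(\lambda_0,\gamma)\in\Z\quad\text{for all }\gamma\in\Delta'.
\end{equation}
By Lemma~\ref{halves}, a root $\gamma$ with $2\gamma\in\Delta'$ therefore lies
in $\Delta'$.

\subsubsection{Square roots}
Choose an odd function $\omega:\C^*\to\{\pm i\}$ such that
$$\omega(y+1)=-\omega(y)\ \text{ for }y\notin\Z,\qquad
\omega(y+2)=-\omega(y)\ \text{ for odd }y\in\Z.$$
For instance, take $i\sin\pi y$ on $\frac12+\Z$ and $i\sin(\pi y/2)$ on the odd
integers. The other non-integral cosets of $\Z$ come in opposite pairs, and we
define $\omega$ on one coset of each pair. Since $\omega$ is odd, there is a
function $\sq$ on $\C^*$ with
$$\sq(y)^2=y,\qquad\sq(y)\sq(-y)=\omega(y)y.$$
Extend $\sq$ to the units of $A$ by Hensel's lemma. These identities persist,
with $\omega$ evaluated at the constant term.

Let $\Psi$ be the set of roots outside $\Delta'$ which are isotropic, or even
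and reduced. For $\gamma\in\Psi$ and $\lambda\in\Lambda$ the element
$y_\gamma(\lambda):=n_\gamma(\lambda+\tau,\gamma)$ is a unit. For
$\gamma\notin\Delta'$ we choose the square root $v_\gamma$ in
Lemma~\ref{transport} to be, up to a constant factor,
$$\sq(y_\gamma),\qquad\Gamma(m+1)\sq(y_\gamma),\qquad\Gamma(m+1)$$
for isotropic, even and odd non-isotropic $\gamma$ respectively.

\subsubsection{}\label{chains}
Fix a positive isotropic root $\beta\in\Delta'$. Take a chain as in
Lemma~\ref{adapted} from $\Sigma_0$ to a base containing $\beta$. Transporting
$f_\beta\mapsto f'_\beta$ back along it, we get a matching on all edges with
root $\beta$.

\begin{lem}
The matchings given by two such chains differ by a sign which is the same for
all edges with root $\beta$.
\end{lem}
\begin{proof}
Call a quantity depending on the arrow $\lambda\to\mu=\lambda-\beta$
\emph{rational} if it is the value at $\lambda+\tau$ of one rational function on
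the hyperplane $\beta^\perp$. Evaluation at $\lambda+\tau$ embeds the field of
these functions in $k_\beta$. So a rational quantity with values $\pm1$ is
constant.

By~(\ref{eq:MFF}) and \S\ref{odd}, the elements obtained from $f_\beta$ and
$f'_\beta$ by the reflections are rational. So are $y_\gamma$ and
$\Gamma(m(\lambda)+1)/\Gamma(m(\mu)+1)$. Therefore the ratio of the two
matchings is a rational quantity times
\begin{equation}\label{eq:product}
\prod_\gamma\sq(y_\gamma(\lambda))/\sq(y_\gamma(\mu)),
\end{equation}
where $\gamma$ runs over the positive roots in $\Psi$ which have different
signs for the two final bases. We show that~(\ref{eq:product}) is rational.

The roots orthogonal to $\beta$ contribute $1$. We group the other roots by the
planes they span with $\beta$. By (C1), such a plane contains one pair
$\pm\gamma$ of even reduced roots and one pair $\pm s_\gamma\beta$ of isotropic
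roots other than $\pm\beta$. Since $\beta$ is simple in both final bases, either
both pairs change sign or neither does.

Moreover, $\gamma\in\Delta'$ if and only if $s_\gamma\beta\in\Delta'$. The
``only if'' part is clear. The converse follows from an odd reflection in type
$A(1,0)$. In type $B(1,1)$ one has $2\gamma=\pm(\beta-s_\gamma\beta)$, so
(\ref{eq:integral}) gives $\gamma\in\Phi$.

Thus a plane contributes to~(\ref{eq:product}) two factors or none. On
$\beta^\perp$ one has $y_\gamma=\pm y_{s_\gamma\beta}$. So, up to a rational
quantity, the contribution is $1$ or $\omega(y)/\omega(y-d)$, where
$y:=(\lambda,s_\gamma\beta)$ and $d:=(\beta,s_\gamma\beta)\in\{\pm1,\pm2\}$.
Which alternative occurs does not depend on $\lambda$, and neither does the
class of $y$ modulo $\Z$.

If $y\notin\Z$, then $\omega(y)/\omega(y-d)=(-1)^d$. Let $y\in\Z$. Since
$\lambda+\Z\beta\subset\Lambda$ and $s_\gamma\beta\notin\Delta'$, the set
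$y+\Z d$ does not contain zero. Hence $y$ is odd, $d=\pm2$, and the ratio is
$-1$. In both cases it is independent of $\lambda$.
\end{proof}

\subsubsection{}
Define $\varphi^0$ by choosing one chain for each $\beta$. Consider an
isotropic face with the plane $F$ and the roots $\beta,\beta'$. The admissible
matching $\varphi^F$ of Proposition~\ref{levi} is given by a chain ending in a
base which contains both $\beta$ and $\beta'$. By Lemma~\ref{chains},
$\varphi^0/\varphi^F$ takes equal values on parallel edges. So it is trivial on
the unit squares, and $\varphi^0$ is admissible on this face.\qed

\section{Proof of the main theorem}\label{sect:signs}
In this section we construct a matching on $\Lambda$ which is admissible on
every face.

\subsection{The obstruction}\label{prism}
Let $\varphi$ be a matching on $\Lambda$. For a cycle $z$ in a face $C$ set
$$\chi(z):=\prod_{a\in z}\varphi_a/\varphi^C_a\in\{\pm1\},$$
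where $\varphi^C$ is admissible on $C$. By Theorem~\ref{oneface} this is well
defined, and $\varphi$ is admissible on $C$ if and only if $\chi=1$ on its
cycles. Call a cycle \emph{planar} if it lies in $\Lambda_F$ for a plane $F$.
We extend $\chi$ to planar cycles so that it is multiplicative on each
$\Lambda_F$. The cycles $\Box_ta$ are planar.

\begin{lem}
For $s\in S$ and a planar cycle $z$ one has
\begin{equation}\label{eq:prism}
\chi(z)\chi(sz)=\prod_{a\in z}\chi(\Box_sa).
\end{equation}
\end{lem}
\begin{proof}
Let $s=s_\alpha$ and let $z$ lie in $\Lambda_F$. If $\alpha\in F$, use the
identity $z+sz=\sum_{a\in z}\Box_sa$ in $\Lambda_F$.

Let $\alpha\notin F$. Apply Lemma~\ref{adapted} with $\xi$ on the wall of $E^+$
corresponding to $s$. This makes $\alpha$ simple without reflecting in $\Phi$,
so by Lemma~\ref{transport} it does not change $\chi$. For $a=[\lambda,\mu]$,
Lemma~\ref{squares} gives
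$$\chi(\Box_sa)=b(\lambda)b(\mu)\,\varphi_{sa}/s_*\varphi_a.$$
Indeed, both sides equal $1$ for an admissible matching on the component
containing $\Box_sa$ and $a$, and they change in the same way when signs are
changed. In the product over $z$ the factors $b$ cancel. Since $s_*$ preserves
admissibility, $\prod_{a\in z}\varphi_{sa}/s_*\varphi_a=\chi(sz)/\chi(z)$.
\end{proof}

\subsection{Non-isotropic edges}\label{evenstep}
We choose $\varphi$ on the non-isotropic edges so that $\chi=1$ on all planar
cycles formed by these edges.

We treat each $W$-orbit separately. By \S\ref{weyl} it is the quotient of $W$ by
a standard parabolic subgroup. Let $<$ be its Bruhat order; thus
$s_\alpha\lambda<\lambda$ for $\alpha\in\Phi^+$ with $\xi_\lambda(\alpha)<0$.
Add the vertices one by one, in an order refining $<$. Suppose that $\chi=1$ on
the planar cycles within the set $B$ of the vertices already added, and let
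$\lambda$ be the next vertex.

Take $s=s_\alpha\in S$ with $s\lambda<\lambda$. By the lifting property of the
Bruhat order, the set $\{\mu\mid\mu\leq\lambda\}$ is $s$-stable. Choose
$\varphi$ on $[\lambda,s\lambda]$ arbitrarily. For any other edge
$a=[\lambda,\mu]$ with $\mu<\lambda$, the matching is already defined on the
remaining edges of $\Box_sa$. Define $\varphi_a$ by $\chi(\Box_sa)=1$.

Let $z$ be a cycle of non-isotropic edges of $\Lambda_F$ within
$B\cup\{\lambda\}$. Each vertex of $W_F\lambda$ is joined to the least vertex of
this orbit by a descending path in $\Lambda_F$. So, after adding a cycle within
$B$, we may assume that all vertices of $z$ lie in $W_F\lambda$ and are
$\leq\lambda$.

If $\alpha\in F$, add to $z$ the cycles $\Box_sa$ for its edges $a$ at
$\lambda$. The only edge of the result which can contain $\lambda$ is
$[\lambda,s\lambda]$. Being a cycle, the result avoids $\lambda$. Hence
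$\chi(z)=1$.

If $\alpha\notin F$, then $z$ avoids $s\lambda$. So $sz$ lies within $B$, as do
the cycles $\Box_sa$ for the edges $a\in z$ not containing $\lambda$.
By~(\ref{eq:prism}), $\chi(z)=1$. This completes the induction.

\subsection{Isotropic edges}\label{oddstep}
Extend $\varphi$ arbitrarily to the isotropic edges. For an isotropic edge $a$
and $s\in S$ set $o(s,a):=\chi(\Box_sa)$. Extend $o$ to words in $S$ by the rule
$o(ww',a)=o(w,w'a)o(w',a)$. Since $\Box_s(sa)=\Box_sa$, one has $o(ss,a)=1$.

Apply~(\ref{eq:prism}) to $z=\Box_ta$, where $t$ is a reflection. By
\S\ref{evenstep} we get
$$\chi(\Box_{sts}(sa))=o(s,ta)\,\chi(\Box_ta)\,o(s,sa).$$
By induction, $o(w,a)=\chi(\Box_ta)$ for every palindromic word $w$ of odd
length which represents $t$. A Coxeter relation $(ss')^n=1$ can be written as an
equality $s=s'ss'\cdots s'$ of two such words. Hence $o(w,a)$ depends only on
the image of $w$ in $W$.

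We claim that $o(w,a)=1$ if $wa=a$. If $w$ fixes both ends of $a$, it is a
product of reflections $t$ fixing both ends, and $\Box_ta=0$ for them. If $w$
interchanges the ends, then by \S\ref{weyl} some reflection fixes the midpoint
of $a$ but not its ends. By Lemma~\ref{faces}~(iv), $a$ is folded, and it is
enough to consider $w=s_\alpha s_{\alpha'}$. Then $o(w,a)$ is the value of
$\chi$ on $\Box_{s_{\alpha'}}a+\Box_{s_\alpha}(s_{\alpha'}a)$. This is a planar
cycle of non-isotropic edges, and the claim follows.

Choose an edge $a_0$ in each $W$-orbit of isotropic edges, and multiply
$\varphi_{wa_0}$ by $o(w,a_0)$. After this
\begin{equation}\label{eq:equivariant}
\chi(\Box_ta)=1\quad\text{for all reflections $t\in W$ and all edges $a$}.
\end{equation}
By~(\ref{eq:prism}), $\chi$ is now $W$-invariant. We are still free to change
the sign on any $W$-orbit of isotropic edges, and we fix these signs as follows.

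\subsubsection{Folded edges}
By~(\ref{eq:equivariant}) and Lemma~\ref{cycles}, $\varphi$ is admissible on a
mixed face, possibly after a change of sign on the edges folded in it. By
Lemma~\ref{faces}~(iv), the $W$-orbits of folded edges correspond bijectively to
the $W$-orbits of the faces in which they are folded. Since $\chi$ is
$W$-invariant, we can choose the signs on these orbits so that $\varphi$ is
admissible on all mixed faces.

\subsubsection{Non-folded edges}
By Lemma~\ref{faces}~(iv), no wall strictly separates the ends of a non-folded
isotropic edge. So its orbit contains exactly one edge $[\lambda,\mu]$ with
$\xi_\lambda,\xi_\mu$ in the closure of $E^+$. We choose the sign so that
$\varphi=\varphi^0$ on this edge, where $\varphi^0$ is given by
Proposition~\ref{isomatching}.

\subsection{Isotropic faces}
The matching $\varphi$ is now admissible on all non-isotropic and mixed faces.
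It remains to show that $\chi(z)=1$ for the boundary $z$ of a unit square in an
isotropic face. Let $\beta,\beta'$ be its roots.

Suppose that no $\alpha^\vee$, $\alpha\in\Phi$, takes both positive and negative
values on the vertices of $z$. Then a $W$-conjugate of $z$ is mapped to the
closure of $E^+$. There $\varphi=\varphi^0$, so $\chi(z)=1$.

Otherwise take such an $\alpha$, and let $G$ be spanned by
$\alpha,\beta,\beta'$. The span of $\beta,\beta',\delta$ is three-dimensional
and totally isotropic, so $\delta\notin G$. We show that
$\Delta\cap G\subset\Delta'$ and that $z$ is a sum of cycles lying in mixed
faces of $\Lambda_G$. This suffices: by Proposition~\ref{levi}~(ii), on all
faces of $\Lambda_G$ the function $\chi$ is given by the single function
$\varphi/\varphi^G$ on edges. By (C1) and (C2) there are two cases.

\subsubsection{Case when $\Delta\cap G$ is reducible}
We may assume that $(\alpha,\beta')=0$. Then both edges of $z$ with root
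$\beta$ are folded, and $\Delta\cap G=B(1,1)\cup\{\pm\beta'\}\subset\Delta'$.
Let $t,t'$ be the two reflections of $B(1,1)$, and let $a$ be an edge of $z$
with root $\beta'$. Then $tt'a$ is the opposite edge. Hence
$z+\Box_{t'}a+\Box_t(t'a)$ is a sum of two triangles, each lying in a mixed
face.

\subsubsection{Case when $\Delta\cap G=A(1,1)$}
The values of $\alpha^\vee$ on the vertices are $n,n+1,n,n-1$ in cyclic order,
so $n=0$. Thus two opposite vertices are orthogonal to $G$. Therefore
$\Delta\cap G\subset\Delta'$, and both reflections $t,t'$ of $A(1,1)$ lie in
$W$. The element $tt'$ fixes these two vertices and interchanges the other two.
Let $a_1,a_2$ be the edges of $z$ at one of the other two vertices. Then
$$z=\sum_{i=1,2}\bigl(\Box_{t'}a_i+\Box_t(t'a_i)\bigr),$$
as required.

\subsection{End of the proof}
The matching $\varphi$ is admissible on all faces, and on all strings by
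Proposition~\ref{levi}~(iii). By Corollary~\ref{localglobal} and
Lemma~\ref{matchings} there is an $A$-linear equivalence
$\CO_A(\Lambda)\to\CO'_A(\Lambda)$ which matches the Verma modules and the dual
Verma modules. Its restriction to the modules killed by the maximal ideal of
$A$ is an equivalence $\CO(\Lambda)\to\CO'(\Lambda)$. It matches the simple
modules, as they are the simple quotients of the Verma modules. This proves
Theorem~\ref{main}.\qed

\end{document}
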